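\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\sF}{{\mathsf F}}
\newcommand{\sG}{{\mathsf G}}
\newcommand{\ov}{\overline}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\proofbox}{\hfill$\Box$\medskip}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\begin{document}
\title{Full-wave visibility of weakly birefringent media}
\author{Claude}
\date{Autonomous unpublished manuscript}
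\maketitle

\begin{abstract}
Two electromagnetic media related by a change of variables cannot be told
apart from the outside. The converse is known for smooth media in which the
wave speed does not depend on the polarization. We show that it survives
when this structure is broken. Near any polarization-independent medium
whose travel time metric is simple, exterior measurements on a finite time
interval determine an arbitrary smooth lossless medium, with all 21 of its
constitutive parameters unknown, up to a change of the space and time
variables. The determination is stable. Both media being compared may be
birefringent, and nothing is assumed about their optic axes or about the
set where the two speeds coincide.

The proof uses pairs of waves which are refocused at one point and then
separate. It needs no description of the singularities of waves near
multiple characteristics. The same method determines the density and the
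full anisotropic stiffness tensor of an elastic body which is close to a
homogeneous isotropic one.
\end{abstract}

\section{Introduction}

The theory of cloaking \cite{GLU,Le,PSS,GKLU} grew out of one fact: Maxwell's
equations keep their form under a change of variables, so that a medium and
its pullback look the same to an outside observer. If the change of
variables is allowed to shift time, the pullback acquires a
magneto-electric coupling \cite{LP}. It is natural to ask whether these are
the only ways in which two nonsingular media can agree at all frequencies.

The answer is positive when the permittivity $\e$ and the permeability
$\mu$ are scalar multiples of each other. This was proved by Kurylev,
Lassas and Somersalo \cite{KLS}; for results at a fixed frequency under the
same assumption see \cite{OPS,KSU}. Such a medium has one wave speed for
both polarizations. All the cloaks of Greenleaf, Kurylev, Lassas and
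Uhlmann \cite{GKLU} are of this kind, and these authors ask what happens
for general anisotropic materials. The assumption is very restrictive: it
fails for most crystals, and almost any small perturbation destroys it.

For independent $\e$ and $\mu$, Holman and Torega \cite{HT} study the
recovery of the parameters at the boundary. In the static limit, the recent
solution of the smooth anisotropic Calder\'on problem \cite{OAI} identifies
each of $\e$ and $\mu$ up to a diffeomorphism of its own. It does not say
that the two diffeomorphisms agree, and it does not apply in the presence
of magneto-electric coupling. We will not use it.

The standard methods break down for birefringent media. The boundary
control method \cite{Be,KLS} depends on an exact match between the speed of
propagation and the speed of unique continuation, which is lost when there
are two speeds. Methods based on travel times need to follow singularities,
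but the multiplicity of the characteristics varies. In particular, when a
smooth birefringent body sits in an isotropic surrounding, the two speeds
agree to infinite order along its edge. Smallness of the birefringence does
not remove these difficulties, since it perturbs the principal symbol and
so has an effect of order one on waves of high frequency.

We now describe our results. Let $M_0$ be a polarization-independent medium
whose travel time metric is simple; it need not be close to a constant. We
consider all smooth lossless media in a $C^N$ neighborhood of $M_0$,
including those with magneto-electric coupling. Theorem \ref{main} says
that two such media with the same exterior measurements differ by a change
of variables
\[
(t,x)\longmapsto (t+\varphi(x),\Phi(x)),
\]
and it gives a stability estimate. There is no genericity assumption, and
neither medium has to equal $M_0$. Theorem \ref{elastic} is the
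corresponding result for elastic waves near a homogeneous isotropic medium.
There no ambiguity remains: the density and the 21 stiffness coefficients
are determined. Earlier interior results for elastic waves concern special
symmetry classes, e.g., \cite{Ra,SUV,dHUV}; for general anisotropy at the
boundary, see \cite{ISSW}.

These theorems are local in the space of media. We do not settle the global
problem for arbitrary birefringent media.

The main idea concerns the fine scales of the difference of two media.
Rather than send in a sharp pulse, which the medium splits in an
uncontrolled way, we use the wave which \emph{becomes} a sharp pulse at a
chosen point and time. We take one such wave in each medium, moving in
different directions. Their polarizations are unknown away from the focus,
but there the two waves do not overlap. Thus their product only sees the
medium near the focus, where the coefficients can be frozen. The coarse
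scales are handled by the linearized problem at $M_0$, which we solve for
all 21 parameters.

Several ingredients come from elsewhere. The overall scheme, in which a
high frequency estimate and injectivity of the linearization give local
uniqueness, is that of Stefanov and Uhlmann for Riemannian metrics
\cite{SU1,SU2}. Refocusing is the principle of time reversal \cite{Fi}, and
the recovery of fine scales from reflections is classical in linearized
imaging \cite{By,SdH}. We use the almost invariant projections of \cite{NS}
and an energy argument of the kind developed by Ivrii \cite{Iv}. The
linearized problem is treated by adapting the boundary control method, with
Tataru's theorem \cite{Ta}. The integral formula used to fix coordinates is
a curved version of Reshetnyak's \cite{Re}.

In \S2 we set up the problem and state the main theorem. The refocused
waves are constructed in \S3, and \S4 identifies what they detect. The
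linearized problem is solved in \S5. In \S6 we fix the coordinates, and the
proof is completed in \S7. Elastic waves are treated in \S8.

\section{Geometry and basic constructions}

\subsection{Media and measurements}

A \emph{medium} is a real, symmetric, uniformly positive $6\times6$ matrix
function $M$ on $\R^3$, which relates $u=(E,H)$ to $(D,B)=Mu$. Its diagonal
blocks are $\e$ and $\mu$. Maxwell's equations read
\begin{equation}\label{max}
P_Mu:=M\p_tu+A(\p)u=J,\qquad A(\xi)(E,H)=(-\xi\times H,\ \xi\times E).
\end{equation}
The matrix $A(\xi)$ is symmetric, so $P_M$ is formally skew-adjoint.

Let $\Omega$ be the unit ball. For a Riemannian metric $g$ put
$\e_g=|g|^{1/2}g^{-1}$.

\begin{definition}
A \emph{simple background} is a smooth medium
\[
M_0=\diag(\alpha^{-1}\e_g,\ \alpha\,\e_g),\qquad \alpha(x)>0,
\]
equal to the identity outside a compact set, for which $\ov\Omega$ and a
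larger concentric ball $\ov\Omega{}'$ have the following properties. Each
is a simple manifold for $g$, i.e., its boundary is strictly convex and any
two of its points are joined by a unique geodesic, depending smoothly on
them. A geodesic which leaves either ball does not return to it.
\end{definition}

Geodesic segments in $\ov\Omega{}'$ are then minimizing in $\R^3$. We fix
$T_0>\operatorname{diam}_g\Omega'+2$, so that unit speed geodesics starting
in $\ov\Omega{}'$ lie outside it for $|t|\ge T_0$, and put $T=4T_0$. We also
fix $\chi\in C_0^\infty(\Omega')$ with $\chi=1$ near $\ov\Omega$.

All media below equal $M_0$ outside $\Omega$. Let
$\cO=(-T,T)\times(\R^3\setminus\ov\Omega)$. For $J\in L^2(\cO)$, let $u^J$
solve (\ref{max}) and vanish for $t\le -T$. The measurements are described
by
\[
L_MJ=u^J|_{\cO},\qquad
d(M_1,M_2)=\|L_{M_1}-L_{M_2}\|_{H^{1/4}(\cO)\to L^2(\cO)}.
\]
The operator $L_M$ is determined by the Cauchy data on
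$(-T,T)\times\p\Omega$ of the waves in $\Omega$ which vanish initially.
Indeed, if two media have the same Cauchy data, a wave in one can be
replaced inside $\Omega$ by a wave in the other without any change outside.

Differences of media are measured in the H\"older--Zygmund norm
\[
\|V\|_*=\sup_{j\ge0}2^{-j/4}\|\Delta_jV\|_{L^\infty},
\]
where $\Delta_j$ are the Littlewood--Paley blocks. Splitting the sum over
$j$ at $2^j=1/h$ gives, for $0<h\le1$,
\begin{equation}\label{dual}
|\langle V,\Theta\rangle|\le C\|V\|_*\,h^{-1/4}
\big(\|\Theta\|_{L^1}+h\|\nabla\Theta\|_{L^1}\big).
\end{equation}

\subsection{Changes of variables}

Let $Z=(X,\varphi)$ consist of a vector field and a function, both
vanishing outside $\Omega$, such that $\Phi=\mathrm{id}+X$ is a
diffeomorphism. With $Q=\diag(D\Phi,D\Phi)$, put
\[
u^Z(t,x)=Q^Tu(t+\varphi(x),\Phi(x)),\qquad
M^Z=\det(D\Phi)\,Q^{-1}(M\circ\Phi)Q^{-T}-A(\nabla\varphi).
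\]
If $P_Mu=J$ with $J$ supported outside $\Omega$,then $P_{M^Z}u^Z=J$, and $u^Z=u$ outside $\Omega$. Hence $L_{M^Z}=L_M$
whenever $M^Z$ is positive. The linearization of $Z\mapsto M_0^Z$ is
\[
\cG Z=\diag\big({\mathcal L}_X(\alpha^{-1}\e_g),\ {\mathcal L}_X(\alpha\e_g)\big)
-A(\nabla\varphi),
\]
where ${\mathcal L}_X\e=X\cdot\nabla\e+(\nabla\cdot X)\e-DX\,\e-\e\,DX^T$.

\begin{theorem}\label{main}
There is an integer $N$ such that, for every simple background $M_0$, there
are $\delta,C>0$ with the following property. If $M_1,M_2$ are smooth
media, equal to $M_0$ outside $\Omega$, and $\|M_j-M_0\|_{C^N}\le\delta$,
then for some change of variables $Z$,
\begin{equation}\label{stab}
\|M_2^Z-M_1\|_*\le C\,d(M_1,M_2).
\end{equation}
In particular, the following are equivalent:
\begin{enumerate}
\item $L_{M_1}=L_{M_2}$.
\item $M_1=M_2^Z$ for a smooth change of variables $Z$.
\end{enumerate}
\end{theorem}

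{\bf Remarks.} (i) If neither medium has magneto-electric coupling, then
$\varphi=0$ in the second statement, and one diffeomorphism carries
$(\e_1,\mu_1)$ to $(\e_2,\mu_2)$. If moreover $\mu_1=\mu_2$, as for
non-magnetic materials, then $\Phi$ is an isometry which is the identity
outside $\Omega$. Thus $\Phi=\mathrm{id}$ and $\e_1=\e_2$.

(ii) Every pullback of the vacuum by a smooth diffeomorphism $\Phi$ as
above is a simple background. So an invisible medium near such a device is
again a transformation medium, and a small defect in the device is
determined by the measurements, up to a change of variables.

(iii) The proof bounds $M_2^Z$ in $C^{N-2}$. By interpolation, (\ref{stab})
gives H\"older stability in the uniform norm.
\medskip

The measurements enter only through the following identity.

\begin{lemma}\label{ident}
Let $J,J'\in C_0^\infty(\cO)$. Suppose that $P_{M_1}u=J$ with $u=0$ for
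$t\le-T$, and that $P_{M_2}u'=J'$ with $u'=0$ for $t\ge T$. Then
\begin{equation}\label{id}
\int_{-T}^T\!\!\int (M_2-M_1)\p_tu\cdot\ov{u'}\,dx\,dt
=\int_{\cO}(L_{M_2}-L_{M_1})J\cdot\ov{J'}\,dx\,dt .
\end{equation}
\end{lemma}

\pf Let $u+w$ be the wave generated by $J$ in $M_2$. Then
$P_{M_2}w=-(M_2-M_1)\p_tu$. Pair this with $u'$ and use skew-adjointness.
\proofbox

By continuity, (\ref{id}) extends to sources in $H^1_0(\cO)$.

\section{Refocused waves}

The eigenvalues of $M_0(x)^{-1}A(\xi)$ are $0$ and $\pm|\xi|_g$, each of
multiplicity two. With \S8 in mind, we write $\lambda(x,\xi)$ or
$\lambda'(x,\xi)$ for a positive eigenvalue. By a \emph{ray} we mean the
projection to $\R^3$ of an integral curve of its Hamilton flow. We use the
semiclassical Weyl calculus \cite{Zw} and the norms
$\|u\|_{H^2_h}=\sum_{|\beta|\le2}\|(h\p)^\beta u\|_{L^2}$.

\subsection{A single wave}

If $P_Mu=0$, then $v=M^{1/2}u$ solves $ih\p_tv={\mathcal H}v$, where
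\[
{\mathcal H}=M^{-1/2}A(-ih\p)M^{-1/2}
\]
has principal symbol ${\mathcal H}_0=M^{-1/2}A(\xi)M^{-1/2}$. If $M$ is
close to $M_0$, the eigenvalues of ${\mathcal H}_0$ near $\lambda$ may
cross each other in any way. However, as a group they stay apart from the
remaining ones, so their total projection $\pi(x,\xi)$ is as smooth as $M$.

By \cite{NS} there is a formal self-adjoint symbol
$\Pi=\pi+h\Pi_1+\cdots$ which is idempotent and commutes with
${\mathcal H}$ for the Weyl product. It is obtained by integrating the
formal resolvent of ${\mathcal H}$ over a contour around this group of
eigenvalues.

Let $f$ be a vector function with $\hat f\in C_0^\infty(\R^3\setminus0)$,
and let $x_0\in\ov\Omega{}'$. Denote by $\Gamma_t$ the set of positions at
time $t$ of the rays of $\lambda$ starting from $\{x_0\}\times\supp\hat f$.
Their frequencies stay in a fixed compact annulus, because $\lambda$ is
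conserved. Take $\theta\in C_0^\infty(\R^3\setminus0)$ equal to one near
that annulus. Let $\Pi^h$ be the quantization of $\theta(\xi)$ times the
first $n$ terms of $\Pi$, where $n$ is a large fixed integer. The
\emph{refocused wave} is the solution of
\begin{equation}\label{focus}
P_Mu=0,\qquad u(0)=M^{-1/2}\,\Pi^h\Big[h^{-3/2}f\Big(\frac{\cdot-x_0}h\Big)\Big].
\end{equation}

\begin{lemma}\label{packet}
There is an integer $N_0\ge4$ such that, for every $f$ and $\eta>0$, there
are $\delta,C>0$ with the following property. If
$\|M-M_0\|_{C^{N_0}}\le\delta$ and $0<h\le1$, then
$\|u(t)\|_{H^2_h}\le C$ for $|t|\le T$, and
\begin{equation}\label{tail}
\|u(t)\|_{H^2_h(\{\dist(x,\Gamma_t)>\eta|t|\})}\le C\Big(\frac h{|t|}\Big)^2,
\qquad h\le|t|\le T .
\end{equation}
\end{lemma}

\pf The first bound is the usual energy estimate. For (\ref{tail}), make
the dilation $x=x_0+|t|x'$, and the same dilation of time. It replaces $h$
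by $h/|t|$, commutes with the construction (\ref{focus}), and turns $M_0$
into a member of a family bounded in $C^\infty$. It is therefore enough to
treat $t=\pm1$, uniformly over such a family. We take $t=1$.

Below, $r$ is an exponent which can be made as large as we wish by
increasing $n$, an integer $m$, and the number $N_0$ of derivatives used in
the calculus. These choices do not depend on $f$ or $\eta$.

Consider the bounded self-adjoint operator
\[
{\mathcal H}'=\Pi^h{\mathcal H}\Pi^h+(1-\Pi^h)(\theta\lambda)^w(1-\Pi^h).
\]
Microlocally in the region where $\theta=1$, it commutes with $\Pi^h$ and
agrees with ${\mathcal H}$ on the range of $\Pi^h$, up to $O(h^r)$. Its
principal symbol there is $\lambda I+b$, where
$b=\pi({\mathcal H}_0-\lambda)\pi$ is Hermitian and is $O(\delta)$ in
$C^1$. Put $v(t)=e^{-it{\mathcal H}'/h}M^{1/2}u(0)$.

Let $\kappa_t$ be the Hamilton flow of $\lambda$. Choose a smooth function
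$0\le\rho\le1$ on phase space, which vanishes near
$\{x_0\}\times\supp\hat f$ and equals one outside a small neighborhood of
this set. The neighborhood is taken so small that, for $0\le t\le1$, its
image under $\kappa_t$ lies well inside the region $\theta=1$ and projects
to within $\eta/2$ of $\Gamma_t$. Let $\psi$ be smooth and nondecreasing,
with $\psi(s)=0$ for $s\le0$ and $\psi(s)=1$ for $s\ge1/(8m)$. Define the
scalar symbols
\[
a_j=\psi\Big(\rho\circ\kappa_{-t}-\frac t4-\frac j{4m}\Big),
\qquad 0\le j\le m .
\]
Then $a_{j-1}=1$ near $\supp a_j$, and $a_m=1$ where
$\rho\circ\kappa_{-t}=1$. For small $\delta$ we have, as Hermitian
matrices,
\[
\p_ta_j^2+\{\lambda I+b,a_j^2\}
=2\psi\psi'\Big(-\frac14+\{b,\rho\circ\kappa_{-t}\}\Big)\le0 .
\]
Also $a_j^wv(0)=O(h^r)$. The sharp G\aa rding inequality for systems now
gives
\[
\sup_{0\le t\le1}\|a_j^wv\|_{L^2}^2\le
Ch\sup_{0\le t\le1}\|a_{j-1}^wv\|_{L^2}^2+O(h^r).
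\]
After $m$ steps, $a_m^wv=O(h^r)$.

Thus $v$ is concentrated where $\theta=1$ and within $\eta/2$ of
$\Gamma_t$. By Duhamel's formula, $(1-\Pi^h)v=O(h^r)$. It follows that
$\theta(-ih\p)v$ solves $ih\p_tv={\mathcal H}v$ up to $O(h^r)$ in $H^2_h$.
By the energy estimate it differs from $M^{1/2}u$ by $O(h^2)$ in $H^2_h$.
This proves (\ref{tail}). \proofbox

\subsection{The product of two waves}

Fix $x_*\in\ov\Omega$ and freeze the coefficients at $M_0(x_*)$. A
\emph{reflection pair} at $x_*$ consists of two plane waves of this
homogeneous medium,
\[
e^{i(y\cdot p_0-t\lambda(p_0))}a_0,\qquad
e^{i(y\cdot q_0-t\lambda'(q_0))}b_0,
\]
with real amplitudes, $\lambda(p_0)=\lambda'(q_0)$ and $p_0\ne q_0$. We say
that the pair is \emph{along} any vector parallel to $p_0-q_0$. The two
corresponding rays from $x_*$ have different initial velocities. By
simplicity, they do not meet again in $\ov\Omega{}'$.

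Extend $a_0,b_0$ to smooth eigenvectors $a(p),b(q)$. For nonnegative
$f_1,f_2\in C_0^\infty$ supported near $p_0,q_0$, put
\[
U=\int e^{i(y\cdot p-t\lambda(p))}f_1(p)a(p)\,dp,\qquad
U'=\int e^{i(y\cdot q-t\lambda'(q))}f_2(q)b(q)\,dq,
\]
\begin{equation}\label{Theta}
\Theta(y)=\int_{\R}\p_tU\otimes\ov{U'}\,dt=\int e^{iy\cdot\xi}\,\vartheta(\xi)\,d\xi .
\end{equation}
Carrying out the integration in $t$, we find
\[
\vartheta(\xi)=-2\pi i\int\delta_0\big(\lambda(p)-\lambda'(p-\xi)\big)\,
\lambda(p)f_1(p)f_2(p-\xi)\,a(p)\otimes\ov{b(p-\xi)}\,dp .
\]
As the two velocities differ, $\vartheta\in C_0^\infty$. If
$f_1(p_0)f_2(q_0)>0$, then $\vartheta(p_0-q_0)$ is a nonzero multiple of an
average of $a\otimes\ov b$. This average tends to $a_0\otimes b_0$ as the
supports shrink.

\begin{proposition}\label{product}
Fix a reflection pair at $x_*$ and let the supports of $f_1,f_2$ be
sufficiently small. Suppose that $M_{1,k},M_{2,k}\to M_0$ in $C^{N_0}$,
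$x_k\to x_*$ and $h_k\to0$. Then there are $\Theta_k\to\Theta$ in
$W^{1,1}(\R^3)$ such that
\[
\Big|\int(M_{2,k}-M_{1,k})(x_k+h_ky)\cdot\Theta_k(y)\,dy\Big|
\le Ch_k^{-1/4}\,d(M_{1,k},M_{2,k}).
\]
\end{proposition}

\pf We drop the index $k$. Let $u$ and $u'$ be the refocused waves in $M_1$
and $M_2$, centered at $x_k$, with profiles $M_0(x_*)^{1/2}U(0)$ and
$M_0(x_*)^{1/2}U'(0)$. In the variables $s=t/h$, $y=(x-x_k)/h$, the
coefficients and their derivatives are bounded and converge locally
uniformly to those of the constant $M_0(x_*)$. The initial data converge as
well. By the energy estimate, $h^{3/2}u\to U$ and $h^{3/2}u'\to U'$ in
$H^2_y$, locally uniformly in $s$.

Next we consider large $s$. If the supports and $\eta$ are small, then for
large $k$ the $\eta|t|$-neighborhoods of $\Gamma_t$ and $\Gamma'_t$ have no
common point in $\supp\chi$, for any $0<|t|\le T$. For small $|t|$ this
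holds because the velocities differ, and for the remaining $t$ by
compactness. At each point of $\supp\chi$ at least one of the two waves is
therefore covered by (\ref{tail}). By the equation and the Cauchy--Schwarz
inequality,
\[
\big\|h^3\chi\,\p_su\otimes\ov{u'}\big\|_{W^{1,1}_y}\le C(1+|s|)^{-2},
\qquad |s|\le T/h .
\]
Dominated convergence gives
\begin{equation}\label{conv}
\int_{-T/h}^{T/h}h^3\chi\,\p_su\otimes\ov{u'}\,ds\longrightarrow\Theta
\quad\hbox{in }W^{1,1}_y .
\end{equation}

It remains to generate these waves from outside. Let $\beta(t)$ be smooth,
with $\beta=0$ for $t\le-T_0-1$ and $\beta=1$ for $t\ge-T_0$. Set
$J=(1-\chi)\beta'M_1u$, so that $\|J\|_{H^{1/4}}\le Ch^{-1/4}$. For
$T_0\le|t|\le T$ the rays lie outside $\Omega'$. Hence, $\eta$ being small,
(\ref{tail}) gives $\chi u=O(h^2)$ in $H^2_h$ at these times. It follows
that $u^J=\beta u+O(h^2)$ and $\chi u^J=\chi u+O(h^2)$ in $H^2_h$, with the
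same bound for $h\p_t$ of the error in $H^1_h$. Reversing time, we obtain a
source $J'$ for $u'$, bounded in $L^2$.

Replace $u,u'$ in (\ref{conv}) by the waves generated by $J,J'$, and call
the result $\Theta_k$. The interval of integration has length $2T/h$, so
the integral changes by $O(h)$ in $W^{1,1}_y$. The claim now follows from
(\ref{id}). \proofbox

\section{Reflection in a homogeneous medium}

We next show that reflection pairs detect everything except a change of
variables.

\begin{lemma}\label{born}
Let $x_*\in\ov\Omega$, $\xi\in\R^3\setminus0$, and let $V$ be a complex
symmetric $6\times6$ matrix. If $Va_0\cdot b_0=0$ for all reflection pairs
at $x_*$ along $\xi$, then $V$ is in the range of the principal symbol of
$\cG$ at $(x_*,\xi)$.
\end{lemma}

\pf A linear change of coordinates, and multiplication of $E$ and $H$ by
reciprocal constants, reduce the claim to $M_0(x_*)=I$ and $\xi=e_3$. Write
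\[
V(E,H)\cdot(E',H')=a(E,E')+b(H,H')+c(E,H')+c(E',H),
\]
with $a$ and $b$ symmetric. Let $e\perp e_3$ be a unit vector and
$f=e_3\times e$. For $s=\sin\gamma$, $k=\cos\gamma$ and $|\gamma|<\pi/2$,
put
\begin{equation}\label{frame}
p_\pm=se\pm ke_3,\qquad n_\pm=p_\pm\times f=se_3\mp ke .
\end{equation}
The plane waves with wave vector $p_\pm$ have amplitudes $(f,n_\pm)$ and
$(n_\pm,-f)$. Three of the resulting conditions are
\begin{align*}
&a_{ff}+2s\,c_{f3}+s^2b_{33}-k^2b_{ee}=0,\\
&b_{ff}-2s\,c_{3f}+s^2a_{33}-k^2a_{ee}=0,\\
&s(a_{f3}-b_{f3})+k(a_{ef}+b_{ef})+sk(c_{e3}-c_{3e})
-c_{ff}+s^2c_{33}-k^2c_{ee}=0 .
\end{align*}
The functions $1,s,s^2,k,sk$ of $\gamma$ are linearly independent, and $e$
is arbitrary. The first two lines give $c_{f3}=c_{3f}=0$ and
$a_{ee}=b_{ee}=-a_{33}=-b_{33}$. The third gives $a_{f3}=b_{f3}$ and
$c_{ee}=c_{33}=0$. Thus
\[
a=b=X_3I-X\otimes e_3-e_3\otimes X
\]
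for some $X\in\C^3$, and $c$ is a multiple of the cross product with $e_3$.
This is the range of the symbol of $\cG$. \proofbox

\section{The linearized problem}

In this section $P=P_{M_0}$.

\begin{proposition}\label{linear}
Let $V$ be a real symmetric matrix of distributions, supported in
$\ov\Omega$, with $\|V\|_*<\infty$. Suppose that
\begin{equation}\label{ker}
\int_{-T}^T\langle V\p_tu,u'\rangle\,dt=0
\end{equation}
for all $u,u'$ as in Lemma \ref{ident} with $M_1=M_2=M_0$. Then $V=\cG Z$
for a distribution $Z$ supported in $\ov\Omega$.
\end{proposition}

Call a field $u$ \emph{solenoidal} if both vector components of $M_0u$ are
divergence free. Solenoidal solutions of $Pu=0$ satisfy a second order
system with time independent coefficients and scalar principal part
$\p_t^2-\Delta_g$. Their singularities therefore travel along geodesics.
They also obey Tataru's theorem \cite{Ta}, in the form for systems given in
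\cite{EINT,KLS}:

\begin{quote}
(UC) A solenoidal solution of $Pu=0$ in the double cone
$\{\dist_g(z,x)+|t|<\ell\}$ which vanishes near
$\{z\}\times(-\ell,\ell)$ vanishes in the whole double cone.
\end{quote}
By mollification in time, this holds for distributions. We write
$I=[-T_0,T_0]$.

\begin{lemma}\label{obs}
For each real $r$, every solenoidal $y\in C(I;H^r)$ supported in
$I\times\ov\Omega$ satisfies
$\|y\|_{C(I;H^r)}\le C\|Py\|_{L^1(I;H^r)}$.
\end{lemma}

\pf Let $y^0$ solve $Py^0=0$ with $y^0(0)=y(0)$. At time $T_0$ its
singularities have left $\Omega'$, so the map
$K:y(0)\mapsto\chi y^0(T_0)$ is compact on solenoidal data supported in
$\ov\Omega$. Since $y(T_0)=\chi y(T_0)$, energy estimates give
\[
\|y\|_{C(I;H^r)}\le C\|Py\|_{L^1(I;H^r)}+C\|Ky(0)\|_{H^r}.
\]
If the last term could not be omitted, a weak limit would be a nonzero
solenoidal solution of $Py=0$ supported in $I\times\ov\Omega$. This
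contradicts (UC). \proofbox

\noindent{\bf Proof of Proposition \ref{linear}.}
We construct an operator which takes each wave to its variation, show that
it is a differential operator, and then identify it.

\medskip
\emph{The variation of a wave.} For $u=u^J$, let $w$ solve $Pw=-V\p_tu$ and
vanish for $t\le-T$. By (\ref{ker}), $w=0$ in $\cO$. Put
$y=w+M_0^{-1}Vu$. Thus $w$ is the variation of $(E,H)$, and $M_0y$ is that
of $(D,B)$. We have
\begin{equation}\label{yeq}
Py=A(\p)M_0^{-1}Vu,\qquad y\ \hbox{is solenoidal},\qquad
\supp y(t)\subset\ov\Omega .
\end{equation}
For two such waves $u_1,u_2$, the time derivative of
\[
\langle M_0w_1,u_2\rangle+\langle u_1,M_0w_2\rangle+\langle Vu_1,u_2\rangle
\]
is $\langle w_1,J_2\rangle+\langle J_1,w_2\rangle=0$. Hence
\begin{equation}\label{skew}
\langle M_0y_1,u_2\rangle+\langle u_1,M_0y_2\rangle=\langle Vu_1,u_2\rangle .
\end{equation}

Let $\cD$ be the space of fields $M_0^{-1}A(\p)a$ with
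$a\in C_0^\infty(\R^3)$. It is preserved by the evolution. Consider sources
$J=A(\p)j$, where $j\in C_0^\infty(\cO)$ is supported in $t<-T_0$. We claim
that the states $u^J(-T_0)$ are dense in $\cD$ in every Sobolev norm.

Indeed, write a functional which annihilates them as $M_0v(-T_0)$, where
$Pv=0$. Then $M_0\p_tv=-A(\p)v$ vanishes outside $\ov\Omega$ for
$-T<t<-T_0$. The solution $\p_tv$ is solenoidal, so by (UC) it vanishes
everywhere at the midpoint of this interval, and hence at all times. Thus
$A(\p)v=0$, and the functional annihilates $\cD$.

Multiplication by $V$ maps $H^{1/3}$ to $H^{-1/3}$. We apply Lemma
\ref{obs} with $r=-4/3$ and pass to the limit. For every solution of $Pu=0$
with $u(0)\in\cD$ we obtain a field $y$ on $I$ satisfying (\ref{yeq}) and
(\ref{skew}), with
\begin{equation}\label{order}
\|y(0)\|_{H^{-4/3}}\le C\|u(0)\|_{H^{1/3}} .
\end{equation}
By (UC), the conditions (\ref{yeq}) determine $y$, even on a slightly
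shorter time interval. Writing $y(0)=Su(0)$, we therefore have
$y(t)=Su(t)$ for small $t$.

\medskip
\emph{Locality.} Let $x\in\Omega'$ and $x'\in\ov\Omega$ be distinct.
Prolong the geodesic from $x$ through $x'$ to a point
$z\in\Omega'\setminus\ov\Omega$, and choose $\ell$ with
$\dist_g(z,x')<\ell<\dist_g(z,x)$. If $u(0)$ is supported close to $x$,
then $u=0$ in the double cone of (UC), by finite speed of propagation. So
$Py=0$ there, and $y=0$ near its axis. Hence $Su(0)=0$ near $x'$.

It follows that the Schwartz kernel of $SM_0^{-1}A(\p)$ on
$\Omega'\times\Omega'$ is supported on the diagonal. This is therefore a
differential operator, whose coefficients are distributions supported in
$\ov\Omega$. By (\ref{order}) it maps $H^{4/3}$ to $H^{-4/3}$. Applying it
to, and pairing it with, oscillating test functions, we see that its order
is at most $8/3$, hence at most two. It annihilates pairs of gradients, so
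it depends only on the first jet of $A(\p)a$. Thus $S$ is a real
differential operator of order at most one. Write its first order part as
$\sum S_j\p_j$, and put $S(\xi)=\sum S_j\xi_j$.

The algebra below is pointwise. It applies to distributional coefficients
after we choose smooth orthonormal frames and pair with test functions.

\medskip
\emph{The first order part.} Introduce the two-forms
\[
\sF=B+E\wedge dt,\qquad \sG=D-H\wedge dt .
\]
A solenoidal solution corresponds to closed forms $\sF$ and $\sG$, where
$\sG$ is a nonzero scalar multiple of $*\sF$ for the metric $-dt^2+g$. We
use the spinor description of plane waves \cite{PR}. A complex null
covector is a product $\zeta=\kappa\otimes\omega$ with
$\kappa,\omega\in\C^2$. The amplitudes $\sF$ of the plane waves with
covector $\zeta$ are spanned by the self-dual form $\kappa^2$ and the
anti-self-dual form $\omega^2$.

The second order terms of (\ref{yeq}) show that $S(\xi)$ commutes with
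$M_0^{-1}A(\xi)$ on the range of this matrix. So $S(\xi)$ preserves the
span of $\kappa^2$ and $\omega^2$, where $\xi$ is the spatial part of
$\zeta$. This holds for real null $\zeta$, and by analytic continuation for
complex ones.

Now $S(\xi)\kappa^2$ is a polynomial of degree three in $\kappa$ and degree
one in $\omega$. Its anti-self-dual part is divisible by $\omega^2$, and so
is zero. Its self-dual part is divisible by $\kappa^2$. Hence
$S(\xi)\kappa^2=(Z_+\cdot\zeta)\kappa^2$ for a space-time vector $Z_+$. In
the same way, $S(\xi)\omega^2=(Z_-\cdot\zeta)\omega^2$.

The first order terms of (\ref{skew}) show that $Z_\pm\cdot\zeta$ is real
for real null $\zeta$. Since $S$ is real and conjugation exchanges the two
kinds of forms, $Z_-=\ov{Z_+}$. Thus $Z_+=Z_-$ is a real vector field
$\varphi\p_t+X$, supported in $\ov\Omega$. Let $Z=(X,\varphi)$.

Differentiating the invariance in \S2.2, we see that the Lie derivatives of
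$\sF$ and $\sG$ along this vector field solve (\ref{yeq}) with $V$ replaced
by $\cG Z$. Their first order part agrees with that of $S$ on plane waves.
Plane waves span all first derivatives allowed by the divergence
conditions, since the tensors $\xi\otimes a$ with $a\perp\xi$ span the
trace free matrices. After subtracting $\cG Z$ from $V$, we may therefore
assume that $S$ has order zero. It remains to show that then $V=0$.

\medskip
\emph{The zeroth order part.} Equations (\ref{yeq}) say that the variations
of $\sF$ and $\sG$, formed from $w$ and $M_0y$, are closed. Each of them
now has the form $R\sF$, where $R$ is a pointwise linear map supported in
$\ov\Omega$.

The first order terms of $d(R\sF)=0$ give
$(\kappa\otimes\omega)\wedge R\kappa^2=0$ for all $\kappa,\omega$. As
$\omega$ varies, $\kappa\otimes\omega$ fills the plane whose area form is
$\kappa^2$. Hence $R\kappa^2$ is a multiple of $\kappa^2$ for every
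$\kappa$, and $R$ is scalar on self-dual forms. The same is true on
anti-self-dual forms. Therefore $R\sF=r_1\sF+r_2\sG$ with scalars
$r_1,r_2$, and
\[
dr_1\wedge\sF+dr_2\wedge\sG=0
\]
for all values of $\sF$. Taking $\sF$ self-dual and then anti-self-dual, we
get $dr_1=dr_2=0$. As $R$ has compact support, $R=0$. Thus $w=y=0$, and
$Vu=M_0(y-w)=0$ for all $u$. \proofbox

\section{Fixing the coordinates}

We need a way to select coordinates which does not alter the media outside
$\Omega$.

\begin{lemma}\label{left}
There is a classical pseudodifferential operator $\cR$ of order $-1$ on
$\Omega'$ such that $\cR\cG Z=Z$ for $Z$ compactly supported in $\Omega'$,
and such that $\supp\cR V\subset\ov\Omega$ whenever
$\supp V\subset\ov\Omega$.
\end{lemma}

\pf There are pointwise linear maps taking $V$ to a symmetric two-tensor
$g_V$ and a one-form $\varpi_V$, such that
\[
g_{\cG Z}={\mathcal L}_Xg,\qquad \varpi_{\cG Z}=d\varphi .
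\]
Indeed, $d\varphi$ is read off from the off-diagonal block of $\cG Z$. If
$a,b$ are its diagonal blocks, then
$\alpha a+\alpha^{-1}b=2{\mathcal L}_X\e_g$, and the derivative of
$g\mapsto\e_g$ is invertible in dimension three.

On the unit sphere bundle of $\Omega'$, choose a smooth vector valued
function $k$ and a smooth scalar function $k_0$ with
\[
\int k(x,e)\,g(e,\cdot)\,de=\mathrm{Id},\qquad \int k_0(x,e)\,de=1 .
\]
For $|x|\ge1/2$ we require them to be supported in the directions of the
geodesics which arrive at $x$ from a small ball about the origin. These
directions form a nonempty open set, so such functions exist by a partition
of unity. Let $\gamma$ be the geodesic with initial data $(x,e)$. Define
the two components of $\cR V(x)$ as
\[
-\frac12\int k(x,e)\int_0^\infty g_V(\dot\gamma,\dot\gamma)\,dt\,de,\qquad
-\int k_0(x,e)\int_0^\infty\varpi_V(\dot\gamma)\,dt\,de .
\]

Since $\frac d{dt}g(X,\dot\gamma)=\frac12{\mathcal L}_Xg(\dot\gamma,\dot\gamma)$,
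we have $\cR\cG Z=Z$. For $x\notin\ov\Omega$, the geodesics used have
already left $\ov\Omega$ and do not return, which gives the support
property. By simplicity, the kernel of $\cR$ is $\dist_g(x,x')^{-2}$ times
a smooth function of $x$ and of the geodesic polar coordinates of $x'$.
Such a kernel defines a classical operator of order $-1$. \proofbox

\begin{lemma}\label{gauge}
If $\|M_j-M_0\|_{C^{N_0+2}}\le\delta$ and $\delta$ is small, then there is
a change of variables $Z$ with
\[
\cR(M_2^Z-M_1)=0,\qquad \|M_2^Z-M_0\|_{C^{N_0}}\le C\delta .
\]
\end{lemma}

\pf We work in the space of $Z\in C^{N_0+1,1/2}$ which vanish outside
$\Omega$. The equation is equivalent to
\[
Z=-\cR\big(M_2^Z-\cG Z-M_1\big).
\]
On the ball of radius $C\delta$, the map $Z\mapsto M_2^Z-\cG Z$ into
$C^{N_0,1/2}$ has Lipschitz constant $O(\delta)$. The operator $\cR$ gains
one derivative and preserves support in $\ov\Omega$. The contraction
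principle gives a solution of size $O(\delta)$. \proofbox

\section{Full-wave visibility}

\begin{proposition}\label{key}
There are $\delta,C>0$ such that, if $\|M_j-M_0\|_{C^{N_0}}\le\delta$ and
$\cR(M_2-M_1)=0$, then $\|M_2-M_1\|_*\le C\,d(M_1,M_2)$.
\end{proposition}

\pf Suppose not. Then there are media $M_{1,k},M_{2,k}\to M_0$ in $C^{N_0}$
for which
\[
V_k=\frac{M_{2,k}-M_{1,k}}{\|M_{2,k}-M_{1,k}\|_*},\qquad
d_k=\frac{d(M_{1,k},M_{2,k})}{\|M_{2,k}-M_{1,k}\|_*}
\]
satisfy $\cR V_k=0$ and $d_k\to0$. Choose $h_k=2^{-j_k}$ and $x_k$ with
\begin{equation}\label{peak}
h_k^{1/4}\,|\Delta_{j_k}V_k(x_k)|\ge\frac12 .
\end{equation}
The kernel of $\Delta_j$ decays rapidly, so (\ref{dual}) gives
$\dist(x_k,\Omega)=O(h_k)$. After passing to a subsequence, $x_k$ converges
and either $h_k$ is constant or $h_k\to0$.

First assume that $h_k$ is constant. A subsequence of $V_k$ converges in
the sense of distributions to some $V$, supported in $\ov\Omega$, with
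$\|V\|_*\le1$ and $\cR V=0$. By (\ref{peak}), $V\ne0$. For fixed smooth
sources, the waves in $M_{j,k}$ converge to those in $M_0$ in
$C([-T,T];H^2)$. By (\ref{dual}) we can pass to the limit in (\ref{id}),
which gives (\ref{ker}). Proposition \ref{linear} shows that $V=\cG Z$. But
then $Z=\cR V=0$, a contradiction.

Next assume that $h_k\to0$ and $x_k\to x_*\in\ov\Omega$. Put
\[
W_k(y)=h_k^{1/4}V_k(x_k+h_ky).
\]
By (\ref{dual}), these are bounded in the dual of $W^{1,1}(\R^3)$. Let $W$
be a weak-$*$ limit of a subsequence. By (\ref{peak}), the Fourier
transform $\widehat W$ is not supported at the origin.

Apply Proposition \ref{product} with $x_k$ replaced by $x_k+h_ky_0$, where
$y_0\in\R^3$ is fixed. It gives
$|\langle W_k(\cdot+y_0),\Theta_k\rangle|\le Cd_k$. In the limit, $W$
annihilates all translates of $\Theta$. In the notation of (\ref{Theta}),
\begin{equation}\label{one}
\vartheta(-\xi)\cdot\widehat W(\xi)=0 .
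\end{equation}

Let $r(x,\xi)$ be the principal symbol of $\cR$. We test $\cR V_k=0$
against $\chi(x)\psi((x-x_k)/h_k)$, where
$\hat\psi\in C_0^\infty(\R^3\setminus0)$. By the symbol expansion, the
transpose of $\cR$ acts on this function as the multiplier obtained by
freezing its principal symbol at $x_*$. The relative error, after
localization to $\Omega'$ and rescaling, tends to zero in $W^{1,1}$. Hence
\begin{equation}\label{two}
r(x_*,\xi)\,\widehat W(\xi)=0,\qquad \xi\ne0 .
\end{equation}

Fix $\xi_0\ne0$. By Lemma \ref{left}, $r(x_*,\xi_0)$ is injective on the
range of the symbol of $\cG$. By Lemma \ref{born}, there are therefore
finitely many reflection pairs along $\xi_0$ for which the conditions
$Va_0\cdot b_0=0$, together with $r(x_*,\xi_0)V=0$, force a symmetric
matrix $V$ to vanish. By scaling, and by exchanging the two waves if
necessary, we arrange that $q_0-p_0=\xi_0$ in each pair.

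If the supports of $f_1,f_2$ are small enough, the corresponding equations
(\ref{one}) and (\ref{two}) form a system with smooth coefficients which is
injective at $\xi_0$. It has a smooth left inverse near $\xi_0$, so
$\widehat W=0$ there. As $\xi_0$ was arbitrary, $\widehat W$ is supported
at the origin, again a contradiction. \proofbox

\noindent{\bf Proof of Theorem \ref{main}.}
Take $N=N_0+2$ and choose $Z$ by Lemma \ref{gauge}. Since
$L_{M_2^Z}=L_{M_2}$, Proposition \ref{key} applied to $M_1$ and $M_2^Z$
gives (\ref{stab}).

If $L_{M_1}=L_{M_2}$, then $M_1=M_2^Z$. The upper diagonal block of this
equation says that $\Phi$ is an isometry between the smooth metrics
associated with $\e_1$ and $\e_2$. Hence $\Phi$ is smooth, and the
off-diagonal block shows that $\varphi$ is smooth. The converse was noted
in \S2.2. \proofbox

\section{Appendix: Anisotropic elastic waves}

Let $\rho>0$ be a density, and let ${\mathsf C}$ be a stiffness tensor,
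i.e., a positive symmetric map on symmetric $3\times3$ matrices. The
velocity $v$ and the stress $\tau$ satisfy a system of the form
(\ref{max}), with
\[
u=(v,\tau),\qquad M=\diag(\rho I,{\mathsf C}^{-1}),\qquad
A(\xi)(v,\tau)=-(\tau\xi,\ \xi\odot v).
\]
Here $\odot$ is the symmetrized tensor product. Let $M_0$ be homogeneous
and isotropic, with shear and pressure speeds $c_s<c_p$. Take
$T_0>c_s^{-1}\operatorname{diam}\Omega'+2$, and define $T$, $L_M$ and $d$
as in \S2.

\begin{theorem}\label{elastic}
There are $N,\delta,C$ with the following property. If $M_1,M_2$ are smooth
elastic media, equal to $M_0$ outside $\Omega$, and
$\|M_j-M_0\|_{C^N}\le\delta$, then
\[
\|M_2-M_1\|_*\le C\,d(M_1,M_2).
\]
In particular, $L_{M_1}=L_{M_2}$ implies that $\rho_1=\rho_2$ and
${\mathsf C}_1={\mathsf C}_2$.
\end{theorem}

\pf The positive eigenvalues $c_s|\xi|$ and $c_p|\xi|$ have constant
multiplicity. The two rays of a reflection pair are straight lines
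traversed with different velocities. Hence \S3 applies without change. We
repeat the proof of Proposition \ref{key}, omitting $\cR$. It suffices to
show that the analogues of Lemma \ref{born} and Proposition \ref{linear}
hold with the conclusion $V=0$.

\medskip
\emph{Reflection pairs.} Write
$V=\diag(\varrho I,-{\mathsf C}_0^{-1}K{\mathsf C}_0^{-1})$, where $K$ has
the symmetries of a stiffness tensor. For a pair with wave vectors $p,q$,
velocity amplitudes $v,v'$ and frequency $\lambda$, the condition is
\[
K(p\odot v,\ q\odot v')=\lambda^2\varrho\,v\cdot v' .
\]
Take $\xi=e_3$ and use the notation (\ref{frame}). We choose two shear
waves polarized along $f$, then two polarized along $n_\pm$, and then two
pressure waves. With $G=e\odot e-e_3\odot e_3$, this gives
\begin{align*}
&s^2K_{efef}-k^2K_{3f3f}=c_s^2\varrho,\\
&(s^2-k^2)^2K_{3e3e}-s^2k^2K(G,G)=c_s^2\varrho\,(s^2-k^2),\\
&s^4K_{eeee}+k^4K_{3333}+s^2k^2(2K_{ee33}-4K_{3e3e})=c_p^2\varrho\,(s^2-k^2).
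\end{align*}
Letting $s\to0$ and $s\to1$ in the second line, we get
$K_{3e3e}=-c_s^2\varrho=c_s^2\varrho$. So $\varrho=0$, and for all $e$,
\[
K_{3e3e}=K_{efef}=K_{eeee}=K_{3333}=K_{ee33}=0 .
\]
A planar tensor with the symmetries of $K$ is determined by its totally
symmetric part and by $K_{efef}$. Thus all components of $K$ with an even
number of indices equal to $3$ vanish.

A pressure wave and a shear wave at normal incidence give $K_{333f}=0$.
Shear waves polarized along $f$ and $n_-$ then give
\[
s(s^2-k^2)K_{efe3}+sk^2K_{eef3}=0,
\]
so that $K_{efe3}=K_{eef3}=0$. The second of these equalities implies that
$K_{eew3}=l(e)\,e\cdot w$ for all $e,w\perp e_3$, where $l$ is linear.
Polarizing in $e$, we find $K_{efe3}=l(f)/2$. Hence $l=0$, and $K=0$.

\medskip
\emph{The linearized problem.} Suppose that $V$ satisfies (\ref{ker}), and
take a reflection pair with $\lambda=1$. For
$\psi_1,\psi_2\in C_0^\infty(-2T_0,2T_0)$, the fields
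\[
\chi(x)\psi_1(t-p\cdot x)\,a_0,\qquad \chi(x)\psi_2(t-q\cdot x)\,b_0
\]
are generated by sources in $\cO$. Let $\psi_2$ tend to the Dirac mass.
Then (\ref{ker}) shows that $Va_0\cdot b_0$ annihilates
$\psi_1'((q-p)\cdot x)$, which near $\ov\Omega$ is an arbitrary smooth
function of $(q-p)\cdot x$. Hence $\widehat V(\xi)a_0\cdot b_0=0$ for $\xi$
parallel to $p-q$. By the computation above, $\widehat V=0$. \proofbox

\begin{thebibliography}{dHUV}

\bibitem[Be]{Be} M. Belishev, Recent progress in the boundary control
method, {\it Inverse Problems} {\bf 23} (2007), R1--R67.

\bibitem[By]{By} G. Beylkin, Imaging of discontinuities in the inverse
scattering problem by inversion of a causal generalized Radon transform,
{\it J. Math. Phys.} {\bf 26} (1985), 99--108.

\bibitem[dHUV]{dHUV} M. de Hoop, G. Uhlmann and A. Vasy, Recovery of
material parameters in transversely isotropic media, {\it Arch. Ration.
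Mech. Anal.} {\bf 235} (2020), 141--165.

\bibitem[EINT]{EINT} M. Eller, V. Isakov, G. Nakamura and D. Tataru,
Uniqueness and stability in the Cauchy problem for Maxwell and elasticity
systems, in {\it Nonlinear Partial Differential Equations and their
Applications}, Coll\`ege de France Seminar XIV, North-Holland, 2002,
329--349.

\bibitem[Fi]{Fi} M. Fink, Time reversal of ultrasonic fields I,
{\it IEEE Trans. Ultrason. Ferroelectr. Freq. Control} {\bf 39} (1992),
555--566.

\bibitem[GKLU]{GKLU} A. Greenleaf, Y. Kurylev, M. Lassas and G. Uhlmann,
Full-wave invisibility of active devices at all frequencies, {\it Comm.
Math. Phys.} {\bf 275} (2007), 749--789.

\bibitem[GLU]{GLU} A. Greenleaf, M. Lassas and G. Uhlmann, On nonuniqueness
for Calder\'on's inverse problem, {\it Math. Res. Lett.} {\bf 10} (2003),
685--693.

\bibitem[HT]{HT} S. Holman and V. Torega, Boundary recovery of anisotropic
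electromagnetic parameters for the time harmonic Maxwell's equations,
arXiv:2303.06688.

\bibitem[ISSW]{ISSW} J. Ilmavirta, M. Salo, H. Schl\"uter and D. Windisch,
Boundary determination from the anisotropic elastic Dirichlet-to-Neumann
map, arXiv:2611.04856.

\bibitem[Iv]{Iv} V. Ivrii, {\it Microlocal Analysis and Precise Spectral
Asymptotics}, Springer, 1998.

\bibitem[KSU]{KSU} C. Kenig, M. Salo and G. Uhlmann, Inverse problems for
the anisotropic Maxwell equations, {\it Duke Math. J.} {\bf 157} (2011),
369--419.

\bibitem[KLS]{KLS} Y. Kurylev, M. Lassas and E. Somersalo, Maxwell's
equations with a polarization independent wave velocity: direct and inverse
problems, {\it J. Math. Pures Appl.} {\bf 86} (2006), 237--270.

\bibitem[Le]{Le} U. Leonhardt, Optical conformal mapping, {\it Science}
{\bf 312} (2006), 1777--1780.

\bibitem[LP]{LP} U. Leonhardt and T. Philbin, General relativity in
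electrical engineering, {\it New J. Phys.} {\bf 8} (2006), 247.

\bibitem[NS]{NS} G. Nenciu and V. Sordoni, Semiclassical limit for
multistate Klein--Gordon systems: almost invariant subspaces, and
scattering theory, {\it J. Math. Phys.} {\bf 45} (2004), 3676--3696.

\bibitem[OPS]{OPS} P. Ola, L. P\"aiv\"arinta and E. Somersalo, An inverse
boundary value problem in electrodynamics, {\it Duke Math. J.} {\bf 70}
(1993), 617--653.

\bibitem[OAI]{OAI} OpenAI, Smooth anisotropic uniqueness in the Calder\'on
problem from one boundary patch, preprint, September 2026,
github.com/openai/math.

\bibitem[PSS]{PSS} J. Pendry, D. Schurig and D. Smith, Controlling
electromagnetic fields, {\it Science} {\bf 312} (2006), 1780--1782.

\bibitem[PR]{PR} R. Penrose and W. Rindler, {\it Spinors and Space-Time},
Vol. 1, Cambridge University Press, 1984.

\bibitem[Ra]{Ra} L. Rachele, An inverse problem in elastodynamics:
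uniqueness of the wave speeds in the interior, {\it J. Differential
Equations} {\bf 162} (2000), 300--325.

\bibitem[Re]{Re} Yu. Reshetnyak, Estimates for certain differential
operators with finite-dimensional kernel, {\it Siberian Math. J.} {\bf 11}
(1970), 315--326.

\bibitem[SU1]{SU1} P. Stefanov and G. Uhlmann, Stability estimates for the
hyperbolic Dirichlet to Neumann map in anisotropic media, {\it J. Funct.
Anal.} {\bf 154} (1998), 330--358.

\bibitem[SU2]{SU2} P. Stefanov and G. Uhlmann, Boundary rigidity and
stability for generic simple metrics, {\it J. Amer. Math. Soc.} {\bf 18}
(2005), 975--1003.

\bibitem[SUV]{SUV} P. Stefanov, G. Uhlmann and A. Vasy, Local recovery of
the compressional and shear speeds from the hyperbolic DN map, {\it Inverse
Problems} {\bf 34} (2018), 014003.

\bibitem[SdH]{SdH} C. Stolk and M. de Hoop, Microlocal analysis of seismic
inverse scattering in anisotropic elastic media, {\it Comm. Pure Appl.
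Math.} {\bf 55} (2002), 261--301.

\bibitem[Ta]{Ta} D. Tataru, Unique continuation for solutions to PDE's;
between H\"ormander's theorem and Holmgren's theorem, {\it Comm. Partial
Differential Equations} {\bf 20} (1995), 855--884.

\bibitem[Zw]{Zw} M. Zworski, {\it Semiclassical Analysis}, Amer. Math.
Soc., 2012.

\end{thebibliography}
\end{document}
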